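# Rationally connected manifolds with generically ample cotangent bundle, and an integral form of Yau's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every rationally connected projective manifold of dimension at least three is birational to a projective manifold whose cotangent bundle is generically ample for every polarization. Hence the converse of Miyaoka's generic semipositivity theorem is false, even for rational threefolds. So is the converse of Yau's conjecture on positive holomorphic sectional curvature. In the other direction, a compact Kähler manifold is projective and rationally connected as soon as the minimum of its holomorphic sectional curvature has positive integral. This answers a question of Fan, Wang, Yang and Yau. We answer their companion question on negative curvature in the negative.

## 1. Introduction

All manifolds are complex and connected.

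### Known results

Let $E$ be a holomorphic vector bundle on a compact Kähler manifold $(X,\omega)$. The following are equivalent:

1. Every nonzero torsion-free quotient of $E$ has positive $\omega$-degree.
2. Some Hermitian metric $h$ on $E$ satisfies $\Lambda_\omega\sqrt{-1}R^h>0$.
3. For every positive definite Hermitian tensor $P$, the prescribed Hermitian–Yang–Mills equation $\Lambda_\omega\sqrt{-1}R^h=P$ has a unique solution $h$.

The equivalence of (1) and (2) is due to Li–Zhang–Zhang [LZZ]. That of (2) and (3) is due to Wang–Yang–Yau [WYY]; Fan–Wang–Yang–Yau [FWYY] extended it to Higgs bundles on Hermitian manifolds. We call such a bundle **$\omega$-positive**.

A main aim of this theory is to detect rational curves by curvature. The best previous results are these.

- A compact Kähler manifold is projective and rationally connected if and only if $T_X$ satisfies (2) for some *Hermitian* metric $\omega$ [LZZ]. Equivalently, $T_X$ has a uniformly RC-positive Hermitian metric [QSZ].
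- A *Kähler* metric with holomorphic sectional curvature $H>0$ forces projectivity and rational connectedness. This conjecture of Yau was proved by Heier–Wong [HW] in the projective case and by Yang [Y] in general. Zhang–Zhang [ZZ] extended it to quasi-positive $H$.
- Yau asked whether $H>0$ can characterize rationality. For surfaces it does, by Hitchin and Zhang; see [Z].
- If $X$ is projective and not uniruled, then $c_1(\mathcal F)\cdot\alpha_1\cdots\alpha_{n-1}\le0$ for all subsheaves $\mathcal F\subset T_X$ and all ample classes $\alpha_i$. This is Miyaoka's generic semipositivity theorem [M]. For the question whether the converse holds, see [CP, §1].
- For each $n\ge3$ there is a uniruled $n$-fold on which every Kähler metric has negative total scalar curvature [U].

### New results

**Theorem A.** *Let $M_0$ be a rationally connected projective manifold of dimension $n\ge3$. There is a projective manifold $X$, birational to $M_0$, such that*
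$$c_1(\mathcal F)\cdot\alpha_1\cdots\alpha_{n-1}<0\tag{1}$$
*for every nonzero coherent subsheaf $\mathcal F\subset T_X$ and all Kähler classes $\alpha_1,\dots,\alpha_{n-1}$.*

The result quoted from [U] is the case $\mathcal F=T_X$, $\alpha_1=\dots=\alpha_{n-1}$ of (1), on particular uniruled manifolds. Theorem A treats all subsheaves, all polarizations and every rationally connected birational class.

**Corollary B.** *In every dimension $n\ge3$ there is a smooth rational projective variety $X$ with the following properties.*

1. *$\Omega_X$ is generically ample for every polarization. Thus the converse of Miyaoka's theorem fails.*
2. *$X$ has no Kähler metric with $H\ge0$. Thus the converse of Yau's conjecture fails, and the existence of a Kähler metric with $H>0$ is not a birational invariant.*
3. *For every Kähler metric $\omega$, the bundle $\Omega_X$ is $\omega$-positive and $T_X$ is not. Thus "Hermitian" cannot be replaced by "Kähler" in the characterization of [LZZ].*

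*Proof.* Take $M_0=\mathbb P^n$. By duality, every nonzero torsion-free quotient of $\Omega_X$ has positive degree. This gives item 3. With the Mehta–Ramanathan theorem it shows that $\Omega_X$ is ample on general complete intersection curves of large degree, which is item 1. For $\mathcal F=T_X$, inequality (1) says that every Kähler metric has negative total scalar curvature. By Berger's averaging formula, $H\ge0$ would force nonnegative scalar curvature. This proves item 2. ∎

Both hypotheses of Theorem A are needed. A smooth rational surface is $\mathbb P^2$ or has a fibration by rational curves. Every smooth model of the product of $\mathbb P^1$ with an abelian variety also has such a fibration. The relative tangent sheaf then violates (1) for polarizations near the pullback of an ample class on the base.

The Problem closing §5 of [FWYY] has two parts. Does $\int_X\min H>0$ imply that $X$ is projective and rationally connected? Does $\int_X\max H<0$ (resp. $\le0$) imply that $K_X$ is ample (resp. nef)? We settle both. Put $dV=\omega^n/n!$ and $\kappa(x)=\min_{v\in T_xX,\,|v|=1}R(v,\bar v,v,\bar v)$.

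**Theorem C.** *Let $(X,\omega)$ be a compact Kähler $n$-fold. Every torsion-free quotient $Q$ of $T_X$ of rank $q\ge1$ satisfies*
$$\frac{2\pi}{(n-1)!}\,c_1(Q)\cdot[\omega]^{n-1}\ \ge\ \frac{q(q+1)}2\int_X\kappa\,dV.\tag{2}$$
*If $\int_X\kappa\,dV>0$, then $T_X$ is $\omega$-positive and $X$ is projective and rationally connected.*

No pointwise sign is assumed on $H$. Equality holds in (2) for $Q=T_{\mathbb P^n}$ with the Fubini–Study metric.

**Proposition D.** *Some rational surface has a Kähler metric with $\int\max H\,dV<0$. Its canonical bundle is not nef.*

We do not decide whether all Fano manifolds admit Kähler metrics with $H>0$, or whether blow-ups preserve that property.

To prove Theorem A we blow up a curve of very large degree that is linked, in the sense of [PS], to a fixed union of rational curves. We then perform a resolved inverse flip, modelled on Francia's flip, along one of these rational curves. This traps the whole Kähler cone in a thin region where the exceptional divisor dominates all slopes.

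## 2. The construction

Put $r=n-1\ge2$. We usually omit pullbacks of divisor classes from the notation. Write $\overline{NE}(U)$ for the closed cone of curves of a projective manifold $U$. We use two elementary facts.

**(F1)** If the common intersection of effective divisors $T_i$ on $U$ is a finite, possibly empty, union of irreducible curves $C_j$, then
$$\overline{NE}(U)=\sum_j\mathbb R_{\ge0}[C_j]+\sum_i\big(\overline{NE}(U)\cap\{T_i\ge0\}\big).$$
Indeed, every other irreducible curve meets some $T_i$ properly. The sum on the right is closed because $\overline{NE}(U)$ contains no line.

**(F2)** Let $x_i,y_i$ be nef classes on an $m$-dimensional projective variety, with each $x_i-y_i$ effective. Then $x_1\cdots x_m\ge y_1\cdots y_m$. To see this, replace one factor at a time.

### 2.1. A configuration of rational curves

We use the following standard facts about a rationally connected projective manifold of dimension at least three [K, II.3, II.7, IV.3].

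- Very free rational curves exist. A general deformation of one is embedded and avoids any given closed subset of codimension at least two.
- The sum of the classes of a free and a very free rational curve is the class of a very free rational curve.
- The class of any rational curve becomes a very free class after adding suitable very free classes (smoothing of combs).
- Rational curves span $N_1$; see also [TZ].

In particular, very free classes span $N_1$.

**Lemma 1.** *There is a blow-up $M$ of $M_0$ at a point, with exceptional divisor $\Theta$ and a very ample divisor $A$, containing pairwise disjoint smooth rational curves $R,R_0,\dots,R_m$ such that:*

- *the $[R_j]$ span $N_1(M)_{\mathbb R}$, and $[R]=\sum\mu_j[R_j]$ with all $\mu_j>0$;*
- *$\Theta\cdot R=1$, and $A\cdot R_j>A\cdot R$ for all $j$.*

*Proof.* Blow up a point on an embedded very free curve of $M_0$. The strict transform of this curve is free and has degree one on $\Theta$. Choose very free curves $C_1,\dots,C_m$ that span $N_1(M_0)$ and avoid the point. Adding $C_1$ to the strict transform gives a very free class $C_0$ with $\Theta\cdot C_0=1$.

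The classes $C_0,\dots,C_m$ span $N_1(M)$. Take general very free curves $R$ of class $\sum C_j$ and $R_j$ of class $lC_j$, with $l$ large. ∎

Fix these data and put $C=R\sqcup\bigsqcup R_j$. From now on $s$ is a large integer. **All constants, including those in $O(\cdot)$, depend only on the data just fixed.**

### 2.2. A linked curve

Choose general divisors containing $C$,
$$B_1\in|sA+\Theta|,\qquad B_2,\dots,B_r\in|sA|,$$
and put $P=K_M+\sum B_i=rsA+K_M+\Theta$.

On $\mathrm{Bl}_CM$ the strict transforms of the $B_i$ are general very ample divisors. They cut out a smooth irreducible curve transverse to the exceptional divisor. Their common intersection with an exceptional fibre $\mathbb P^{r-1}$ is both linear and finite, so it has at most one point.

This curve therefore maps isomorphically onto a smooth curve $Z\subset M$, which meets $C$ with distinct tangent directions. The complete intersection $B_1\cap\dots\cap B_r$ is generically reduced and Cohen–Macaulay. Hence it is the reduced nodal curve $C\cup Z$.

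Let $\pi:V\to M$ be the blow-up of $Z$, with exceptional divisor $F$, and put $T_i=\pi^*B_i-F$.

At a node there are coordinates $x,y,u_1,\dots,u_{n-2}$ in which $Z$, $C$ and $C\cup Z$ have ideals $(x,u)$, $(y,u)$ and $(xy,u)$. In the chart $u=xu'$, the equations of the $T_i$ generate $(y,u')$. In the other charts they generate the unit ideal. Thus the scheme $\bigcap T_i$ is the strict transform of $C$. We keep the names $R,R_j$ for its components. The $T_i$ are smooth and transverse along these curves.

Since $K_V+\sum T_i=P-F$, adjunction gives
$$(P-F)\cdot R=(P-F)\cdot R_j=-2.\tag{3}$$
In particular $F\cdot R>0$ and $\#(Z\cap C)=O(s)$. Put $z=A\cdot Z$. For large $s$, adjunction on $C\cup Z$ gives
$$z=s^rA^n+O(s^{r-1}),\qquad \deg K_Z=P\cdot Z-\#(Z\cap C)\ge sz.\tag{4}$$
By (3) and $\Theta\cdot R=1$,
$$T_1\cdot R=-a,\qquad T_i\cdot R=-a-1\quad(i\ge2),\tag{5}$$
where $a=(r-1)s\,A\cdot R+O(1)\ge2$.

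**Lemma 2.** *The class $[R]$ spans an extremal ray of $\overline{NE}(V)$, and no $[R_j]$ lies on this ray.*

*Proof.* Put $L=P-F+2A/(A\cdot R)$. By (3) and Lemma 1, $L\cdot R=0$ and $L\cdot R_j>0$. For each $i$, the class $L-T_i=(r-1)sA+O(1)$ is pulled back from an ample class on $M$.

Let $\zeta\in\overline{NE}(V)$ satisfy $T_i\cdot\zeta\ge0$. Then $L\cdot\zeta\ge0$. Equality forces $\pi_*\zeta=0$ and $T_i\cdot\zeta=0$, hence $\zeta=0$. By (F1), $L$ is nef and $L^\perp\cap\overline{NE}(V)=\mathbb R_{\ge0}[R]$. ∎

### 2.3. Keeping a curve extremal

A **frame** $(\Gamma;T_1,\dots,T_r)$ on a projective $n$-dimensional manifold $U$ consists of a smooth rational curve and effective divisors such that:

- $[\Gamma]$ spans an extremal ray, and $T_i\cdot\Gamma<0$ for all $i$;
- the scheme $\bigcap T_i$ is the disjoint union of $\Gamma$ and finitely many smooth curves whose classes are not on that ray.

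Its **type** is $(-T_1\cdot\Gamma,\dots,-T_r\cdot\Gamma)$. By (5) and Lemma 2, $(R;T_1,\dots,T_r)$ is a frame on $V$ of type $(a,a+1,\dots,a+1)$.

**Lemma 3.** *Take a frame and a subset $I\subset\{1,\dots,r\}$ with $|I|\ge2$. Suppose the connected component $S\supset\Gamma$ of the scheme $\bigcap_{i\in I}T_i$ is smooth of codimension $|I|$. Let $b:U'\to U$ be its blow-up, with exceptional divisor $E$. Put*
$$T_i'=b^*T_i-E\quad(i\in I),\qquad T_i'=b^*T_i\quad(i\notin I).$$
*If a curve $\Gamma'$ maps isomorphically onto $\Gamma$ and $T_i'\cdot\Gamma'\le0$ for all $i\in I$, then $[\Gamma']$ spans an extremal ray.*

*Proof.* Let $\ell$ be a line in an exceptional fibre, so that $\ker b_*=\mathbb R[\ell]$. The set
$$\Phi=\overline{NE}(U')\cap b_*^{-1}(\mathbb R_{\ge0}[\Gamma])$$
is a two-dimensional face. One edge is spanned by $[\ell]$. The other is spanned by $\zeta=[\Gamma']-c[\ell]$ for some $c\ge0$.

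Suppose $c>0$. Then $T_i'\cdot\zeta<0$ for every $i$. On the other hand, $\bigcap T_i'$ misses $E$, so it consists of curves whose classes lie outside $\Phi$. The extremal class $\zeta$ thus belongs to none of the summands in (F1), a contradiction. Hence $c=0$. ∎

### 2.4. The manifold $X$

We perform $a+1$ blow-ups and one blow-down. Exceptional divisors keep their names under strict transform.

**Stage 1.** Blow up $R$, with exceptional divisor $E_0$. The divisors $T_i'$ cut out the coordinate hyperplane subbundles of the $\mathbb P^{r-1}$-bundle $E_0\to R$. Let $\Gamma$ be the section $E_0\cap T_2'\cap\dots\cap T_r'$. It misses $T_1'$, so (5) gives
$$E_0\cdot\Gamma=-a,\qquad T_i'\cdot\Gamma=-1\quad(i\ge2).$$
By Lemma 3, $(\Gamma;E_0,T_2',\dots,T_r')$ is a frame of type $(a,1,\dots,1)$.

**Stage 2.** For $j=1,\dots,a-1$, blow up the intersection of the first two divisors of the current frame. This is a hyperplane subbundle of $E_0$. Call the new exceptional divisor $E_j$. Replace the first divisor of the frame by the strict transform of $E_0$, the second by $E_j$, and the others by their pullbacks.

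The strict transform of $E_0$ is isomorphic to $E_0$, and the other $r-1$ divisors cut out the same hyperplane subbundles on it as before. Their intersection is again a copy of $\Gamma$, on which they have degree $-1$. The degree of $E_0$ on $\Gamma$ increases by one. The strict transform of the old second divisor misses $E_0$.

By Lemma 3 we obtain a frame of type $(a-j,1,\dots,1)$.

**Stage 3.** The frame now has type $(1,\dots,1)$, so $N_\Gamma=\mathcal O(-1)^{\oplus r}$. Blow up $\Gamma$ to obtain a projective manifold $W$, with exceptional divisor $E_a=\mathbb P^1\times\mathbb P^{r-1}$. Let $\Gamma'=\mathbb P^1\times\{\mathrm{pt}\}$. Then
$$T_i'|_{E_a}=\mathcal O(0,1),\qquad E_a\cdot\Gamma'=-1,\qquad K_W\cdot\Gamma'=-1.$$
By Lemma 3, $[\Gamma']$ spans a $K_W$-negative extremal ray. Let $\sigma:W\to X$ be its contraction onto a normal projective variety [KM, Theorem 3.7].

A curve on this ray lies in $E_a$ and has degree zero on $T_1'$. So $\sigma$ contracts exactly the fibres of $E_a\to\mathbb P^{r-1}$. By the Fujiki–Nakano criterion [FN], a divisor that is a $\mathbb P^1$-bundle with normal degree $-1$ on the fibres can be blown down along them to give a complex manifold. That blow-down has the same fibres as $\sigma$, so by normality it equals $\sigma$. Therefore **$X$ is a projective manifold birational to $M_0$.**

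Write $g:W\to V$ and $f=\pi\circ g:W\to M$. We record three properties.

**(W1)** The open set $V\setminus R$ is unchanged in $W$ and in $X$. Each $E_j$ dominates $R$, so $F_W:=g^*F$ is the strict transform of $F$.

**(W2)** The curve $\Gamma'$ maps isomorphically onto $R$, and $E_j\cdot\Gamma'=0$ for $j<a$. Indeed, $E_0$ and $E_{a-1}$ are the divisors $T_1'$ and $T_2'$ of Stage 3, and the other $E_j$ miss the last centre.

**(W3)** At the generic point of $R$, each $\operatorname{ord}_{E_j}$ is a monomial valuation in the local equations of $T_1,\dots,T_r\subset V$. The weights are
$$(1,\dots,1)\ \ (j=0),\qquad (j,j+1,j,\dots,j)\ \ (0<j<a),\qquad (a,a+1,\dots,a+1)\ \ (j=a).$$
In each case they lie between $w_j:=\max(1,j)$ and $2w_j$.

## 3. The ample cone of $X$

Let $\alpha$ be an ample $\mathbb Q$-divisor class on $X$. Write its pullback, which is nef, as
$$\beta=\sigma^*\alpha=D-tF_W-\sum_{j=0}^ac_jE_j,\qquad D\in N^1(M)_{\mathbb Q}.$$

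**Lemma 4.** *We have $t>0$. If $\alpha$ is scaled so that $t=1$, then*
$$D=rsA+O(1),\qquad 0\le c_j\le2w_j,$$
*uniformly in $\alpha$ and $s$.*

*Proof.* Take a general member $\Delta$ of a very ample multiple $|k\alpha|$, and let $\Delta_V$ be its transform on $V$. The divisor $\sigma^*\Delta$ contains no $E_j$. Hence
$$\Delta_V\equiv k(D-tF),\qquad kc_j=\operatorname{ord}_{E_j}\Delta_V\ge0.$$

Choose $x\in R\cap F$ and a line $\ell$ through $x$ in a fibre of $F\to Z$. By (W1) and generality, $\Delta_V$ contains neither $\ell$ nor any $R_j$. Therefore
$$kc_0=\operatorname{mult}_R\Delta_V\le\operatorname{mult}_x\Delta_V\le\Delta_V\cdot\ell=kt.$$
By (W3), $c_j\le2w_jc_0\le2w_jt$.

Since $\beta\cdot\Gamma'=0$, (W2) gives the first of the following relations. The second holds because $R_j\not\subset\Delta_V$:
$$(D-tF)\cdot R=-c_a\le0,\qquad (D-tF)\cdot R_j\ge0.\tag{6}$$
If $t=0$, then (6) and Lemma 1 give $D=0$. All $c_j$ vanish too, so $\beta=0$, which is absurd.

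Now scale so that $t=1$. By (3), the inequalities (6) become
$$(D-P)\cdot R_j\ge2,\qquad \sum_j\mu_j\,(D-P)\cdot R_j\le2.$$
The $R_j$ span $N_1(M)$ and all $\mu_j$ are positive. So $D-P$ lies in a compact set independent of $\alpha$ and $s$. ∎

Let $\alpha_1,\dots,\alpha_r$ be ample $\mathbb Q$-classes, each scaled as in Lemma 4. Put
$$\gamma=\sigma^*\alpha_1\cdots\sigma^*\alpha_r.$$
This class is nonnegative on effective divisors and on nef divisors.

**Lemma 5.** *For large $s$, uniformly in the $\alpha_i$:*

1. *$A\cdot\gamma\le C_1s^r$ for a constant $C_1$;*
2. *$S\cdot\gamma\ge(s/2)^r\,S\cdot A^r$ for every effective divisor $S$ on $W$;*
3. *$F_W\cdot\gamma\ge sz/2$.*

*Proof.* Let $\beta=D-F_W-E$ be any of the $\sigma^*\alpha_i$, where $E=\sum c_jE_j$. By Lemma 4, $(r+1)sA-\beta$ is effective. Item 1 follows from (F2).

Fix $b>0$ such that $bA-\Theta$ is ample and $\mathcal I_R(bA)$ is globally generated on $M$. Put $N=(s+b)A-F$ on $V$. For every $i$, the class $N-T_i$ is pulled back from an ample class on $M$. No curve in $F$ lies in all the $T_i$, so $N|_F$ is nef.

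Let $J\in|bA|$ contain $R$. Then $\operatorname{ord}_{E_j}J\ge w_j$, so $2f^*J-E$ is effective by Lemma 4. We have
$$\beta\equiv\tfrac s2A+N+(2f^*J-E)+A',\tag{7}$$
where
$$A'=D-(\tfrac32s+3b)A=(r-\tfrac32)sA+O(1)$$
is ample on $M$.

For item 2 we may assume that $S$ is prime. If it is $f$-exceptional, the right side is zero. Otherwise choose $J$ and one of the $T_i$ whose pullbacks do not contain $S$. By (7), $(\beta-\frac s2A)|_S$ is effective. Apply (F2) on $S$.

For item 3 choose $J$ not containing $Z$. By (7), $(\beta-\frac s2A-N)|_{F_W}$ is effective. By (F2),
$$F_W\cdot\gamma\ge(\tfrac s2A+N)^r\cdot F\ge\tfrac s2\,A\cdot N^{r-1}\cdot F=\tfrac s2z.$$
The last equality holds because $N$ restricts to $\mathcal O(1)$ on the fibres $\mathbb P^{r-1}$ of $F\to Z$. ∎

## 4. Proof of Theorem A

Since $X$ is rationally connected, $H^{2,0}(X)=0$. Every Kähler class is therefore a positive combination of ample rational classes. By multilinearity it suffices to treat the classes $\alpha_i$ of §3. Saturation does not decrease degree, so we may assume that $\mathcal F$ is saturated. Let $p\ge1$ be its rank.

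For an effective divisor $S$ on $M$, put $\deg S=S\cdot A^r$. The pseudoeffective classes of degree one form a compact set. Hence there is a constant $C_2$ such that
$$C_2(\deg S)A-S\ \text{ is nef for every effective }S.\tag{8}$$

The sheaf $\mathcal F$ induces saturated subsheaves of $T_M$ and $T_W$. Let $L_M$ and $L_W$ be the duals of their determinants. The inclusions give sections
$$\xi_M\in H^0(M,\Lambda^pT_M\otimes L_M),\qquad \xi_W\in H^0(W,\Lambda^pT_W\otimes L_W).$$
Since $\sigma(E_a)$ has codimension two,
$$-c_1(\mathcal F)\cdot\alpha_1\cdots\alpha_r=L_W\cdot\gamma .$$

The bundle $\Omega_M^p(2pA)$ is globally generated because $A$ is very ample. Choose a section $\varphi$ with $\varphi(\xi_M)\not\equiv0$. Define effective divisors
$$S_M=\operatorname{div}\varphi(\xi_M)\in|L_M+2pA|,\qquad S_W=\operatorname{div}(f^*\varphi)(\xi_W)\in|L_W+2pA|.$$
Then $f_*S_W=S_M$, so $S_W\cdot A^r=\deg S_M$.

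**Claim.** *Either $F_W\subset S_W$, or $\deg S_M\ge cs$, where $c>0$ is a constant.*

Suppose first that $Z\subset S_M$. Then $f^*S_M\ge F_W$. Lemma 5 and (8) give
$$\tfrac12sz\le F_W\cdot\gamma\le f^*S_M\cdot\gamma\le C_1C_2\,s^r\deg S_M .$$
By (4), $\deg S_M\ge cs$.

It remains to treat the case $Z\not\subset S_M$ and $F_W\not\subset S_W$. Let $w\in F_W$ be general and put $x=f(w)$. In local trivializations,
$$(\Lambda^pdf)(\xi_W)=u\cdot(\xi_M\circ f)$$
for a meromorphic function $u$. Contracting with $\varphi$ shows that $u$ is a unit at $w$. Hence
$$0\ne\xi_M(x)\in\Lambda^p(\operatorname{im}df_w).$$

The image of $df_w$ is the plane spanned by $T_xZ$ and the normal direction represented by $w$. Let $w$ vary in the fibre $\mathbb P^{r-1}$, which has positive dimension. Two distinct such planes meet exactly in $T_xZ$. So $p=1$ and $\xi_M(x)\in T_xZ$.

Thus $\xi_M|_Z$ is a nonzero section of $T_Z\otimes L_M|_Z$. By (4) and (8),
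$$sz\le\deg K_Z\le L_M\cdot Z\le S_M\cdot Z\le C_2\,z\deg S_M .$$
This proves the Claim.

Apply item 3 of Lemma 5 in the first alternative of the Claim, and item 2 in the second. In both cases $S_W\cdot\gamma\ge c's^{r+1}$ for a constant $c'>0$. By item 1,
$$L_W\cdot\gamma=S_W\cdot\gamma-2p\,A\cdot\gamma\ge c's^{r+1}-2nC_1s^r .$$
The constants do not depend on $s$, $\mathcal F$ or the $\alpha_i$. One sufficiently large $s$ therefore makes this positive for all $\mathcal F$ and all $\alpha_i$. ∎

## 5. Proof of Theorem C

We use an integral identity that appears in Demailly's integrability theorem [D]. Related integral formulas were used under the pointwise hypothesis $H\ge0$ in [ZZ]. The point here is to choose a metric for which the relevant form has norm close to one.

Put $L=\det Q$. The quotient map gives a nonzero section $\eta\in H^0(X,\Omega_X^q\otimes L)$. On the dense Zariski open set $X^\circ$ where $Q$ is locally free, write
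$$T_X=\mathcal K\oplus\mathcal V,\qquad \mathcal K=\ker(T_X\to Q),\qquad \mathcal V=\mathcal K^\perp .$$
Let $e_1,\dots,e_q$ be a unitary basis of $\mathcal V$ at a point of $X^\circ$. There $\eta$ is a nonzero multiple of $e_1^*\wedge\dots\wedge e_q^*$.

Fix a smooth metric $h_0$ on $L$, with real curvature form $\theta_0$, and put $u=|\eta|^2_{h_0}$. On $X^\circ$ the quotient metric on $L$ is $h_0/u$. Its curvature is $\theta=\theta_0+\sqrt{-1}\partial\bar\partial\log u$. Curvature increases in quotients, so
$$\theta(v,\bar v)\ge\sum_{j=1}^qR(v,\bar v,e_j,\bar e_j).$$
In particular $\theta\ge-C\omega$ for some constant $C$. By Berger's formula, the average of $H$ over the unit sphere of $\mathcal V$ is $\frac2{q(q+1)}\sum_{i,j}R(e_i,\bar e_i,e_j,\bar e_j)$. Hence
$$\operatorname{tr}_{\mathcal V}\theta\ge\tfrac{q(q+1)}2\,\kappa.\tag{9}$$

For $\varepsilon>0$ consider the smooth metric $h_\varepsilon=h_0/(u+\varepsilon)$ on $X$. Let $\theta_\varepsilon$ be its curvature, and put $\rho=|\eta|^2_{h_\varepsilon}=u/(u+\varepsilon)$. On $X^\circ$,
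$$\begin{aligned}\theta_\varepsilon&=\rho\theta+(1-\rho)\theta_0+\rho(1-\rho)\sqrt{-1}\,\partial\log u\wedge\bar\partial\log u\\&\ge\rho\theta+(1-\rho)\theta_0.\end{aligned}\tag{10}$$
Thus $\theta_\varepsilon$ is bounded below uniformly in $\varepsilon$.

Let $\{\,,\}$ be the pairing of $L$-valued forms defined by $h_\varepsilon$, and let $D'$ be the $(1,0)$-part of its Chern connection. Since $\eta$ is holomorphic,
$$\sqrt{-1}\,\partial\bar\partial\big(\sqrt{-1}^{\,q^2}\{\eta,\eta\}\big)=\sqrt{-1}^{\,(q+1)^2}\{D'\eta,D'\eta\}-\theta_\varepsilon\wedge\sqrt{-1}^{\,q^2}\{\eta,\eta\}.$$
If $q<n$, wedge with $\omega^{n-q-1}/(n-q-1)!$ and integrate over $X$. Stokes' theorem and the pointwise form of $\eta$ give
$$\int_{X^\circ}\rho\operatorname{tr}_{\mathcal K}\theta_\varepsilon\,dV=\int_X|D'\eta|^2\,dV\ge0.\tag{11}$$
If $q=n$, then $\mathcal K=0$ and (11) is trivial.

The left side of (2) equals $\int_X\operatorname{tr}_\omega\theta_\varepsilon\,dV$. On $X^\circ$, which has full measure, split the integrand as
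$$\rho\operatorname{tr}_{\mathcal K}\theta_\varepsilon+(1-\rho)\operatorname{tr}_{\mathcal K}\theta_\varepsilon+\operatorname{tr}_{\mathcal V}\theta_\varepsilon .$$
By (9), (10) and (11), its integral is at least
$$\frac{q(q+1)}2\int_X\rho\kappa\,dV-C'\int_X(1-\rho)\,dV,$$
with $C'$ independent of $\varepsilon$. Letting $\varepsilon\to0$ proves (2) by dominated convergence.

If $\int_X\kappa\,dV>0$, then (2) says that $T_X$ is $\omega$-positive. By the two theorems of [LZZ] recalled in §1, $X$ is projective and rationally connected. ∎

## 6. Proof of Proposition D

Let $\Sigma$ be the smooth projective curve $y^5=x(x-1)$. It has genus two. The product of the hyperbolic metrics on $\Sigma\times\Sigma$ has $H<0$.

The group $\mu_5$ acts on $\Sigma$ by multiplying $y$. Its diagonal action on $\Sigma\times\Sigma$ is isometric, and free outside finitely many points. The quotient has function field $\mathbb C(x,x',v)$, where $v=y/y'$ and
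$$x(x-1)=v^5x'(x'-1).$$
This is a smooth conic over $\mathbb C(v)$ with the rational point $(0,0)$. So the minimal resolution $S$ of the quotient is a rational surface.

Near a fixed point the action is linear in suitable coordinates $\zeta$. The metric has an invariant potential $|\zeta|^2+\psi$, with $\psi$ smooth and $\psi=O(|\zeta|^4)$.

The resolution of $\mathbb C^2/\mu_5$ has a Kähler form $\omega_1$ that is Euclidean for $|\zeta|\ge1$. To construct it, let $f_i$ generate the ring of invariants and let $\delta$ be small. On the unit ball, take a regularized maximum of the potentials $|\zeta|^2$ and $\delta(1+\sum|f_i|^2)$. Then add a small multiple of a curvature form of a relatively ample exceptional divisor, chosen positive along the exceptional curves and supported near them.

On $|\zeta|\le\varepsilon$, use $\omega_1$ rescaled by the length factor $\varepsilon$. On $|\zeta|\ge\varepsilon$, use the potential
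$$|\zeta|^2+\chi(|\zeta|/\varepsilon)\psi,$$
where $\chi$ is smooth, zero near $[0,1]$, and one on $[2,\infty)$.

For small $\varepsilon$ this defines a Kähler metric on $S$. It agrees with the quotient metric outside a region of volume $O(\varepsilon^4)$, on which its curvature is $O(\varepsilon^{-2})$. Therefore, as $\varepsilon\to0$,
$$\int_S\max H\,dV\longrightarrow\frac15\int_{\Sigma\times\Sigma}\max H\,dV<0.\qquad∎$$
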